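\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Rdb}{\mathbb{R}}
\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\baselineskip 15pt

\title[Weak type estimates for semigroups]{Weak type $(1,1)$ estimates for
$H^\infty$ functional calculus and square functions on noncommutative
$L^1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
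Let $-A$ generate a semigroup which is contractive on the $L^1$-space and on
the $L^2$-space of a semifinite von Neumann algebra. We show that $m(A)$ is of
weak type $(1,1)$ whenever $m$ is a bounded analytic function on the right
half-plane which satisfies H\"ormander's condition of order $s>\frac12$ on the
imaginary axis. The corresponding square functions split into a column part and
a row part of weak type $(1,1)$. The constants do not depend on the semigroup,
and neither the angle $\frac{\pi}{2}$ nor the index $\frac12$ can be lowered.
This applies to every noncommutative diffusion semigroup. The method also solves
a problem of Xu on the lattice valued Dunford-Schwartz inequality.
\end{abstract}

\maketitle

\noindent{\it 2020 Mathematics Subject Classification: Primary 47A60;
Secondary 46L52, 42B25, 47A35.}

\tableofcontents

\section{Introduction.}

The Littlewood-Paley theory of Stein \cite{S} and Cowling \cite{C} makes no
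assumption on the geometry of the underlying space. Contractivity and symmetry
of a semigroup are enough to bound its square functions and the $H^\infty$
functional calculus of its generator on $L^p$, for $1<p<\infty$. The best angle
was found by Carbonaro and Dragi\v{c}evi\'c \cite{CD}, and the growth of the
constants is studied in \cite{X2,LLL}.

Junge, Le Merdy and Xu \cite{JLX} carried this circle of ideas to the
$L^p$-spaces of a semifinite von Neumann algebra $(\M,\tau)$. Their central
observation is that an operator valued function $U(t)$ has two square functions,
$$
S_c(U)=\Bigl(\int_0^\infty U(t)^*U(t)\,\frac{dt}{t}\Bigr)^{\frac12}
\qquad\hbox{and}\qquad
S_r(U)=\Bigl(\int_0^\infty U(t)U(t)^*\,\frac{dt}{t}\Bigr)^{\frac12},
$$
and that the estimate which matches $H^\infty$ functional calculus for $p<2$
involves both. One has to write $U(t)=F(tA)x$ as a sum of two terms, measuring
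the first by $S_c$ and the second by $S_r$.

The present paper uses this splitting on a question which \cite{JLX} does not
take up: {\it are the functional calculus and the square functions of a general
semigroup of weak type $(1,1)$?} The classical positive answers depend on
geometry. They require a doubling measure and heat kernel bounds \cite{DM}, or an
explicit kernel, as for the finite dimensional Ornstein-Uhlenbeck semigroup
\cite{GMST}, or a measure preserving action \cite{JOR}. Dilations, which are the
main tool for $p>1$, do not help, because conditional expectations are unbounded
on weak $L^1$. On von Neumann algebras, weak type estimates are available for
maximal ergodic averages \cite{Y}, for martingales \cite{R1,R2}, and for
operators within reach of noncommutative Calder\'on-Zygmund theory (see
\cite{P1,HX} and the survey \cite{P2}). The endpoint theory developed for general
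noncommutative semigroups is the BMO theory of \cite{JM,FMS}. To our knowledge
the weak type question has remained open in this setting.

We answer it in the affirmative. Let $(T_t)_{t\geq0}$ be a $c_0$-semigroup of
contractions on $L^2(\M)$ which also contracts the $L^1$-norm, and let $-A$ be
its generator. Neither positivity nor selfadjointness is assumed. We prove that
for any $\theta>\frac{\pi}{2}$,
\begin{equation}\label{1calc}
\norm{m(A)x}_{1,\infty}\leq C_\theta\,\norm{m}_{\infty,\theta}\,\norm{x}_1,
\qquad m\in H^\infty(\Sigma_\theta).
\end{equation}
For any $F\in H_0^\infty(\Sigma_\theta)$, we also obtain a decomposition
$F(tA)x=U_c(t)+U_r(t)$ with
\begin{equation}\label{1sq}
\norm{S_c(U_c)}_{1,\infty}+\norm{S_r(U_r)}_{1,\infty}\leq C_F\norm{x}_1.
\end{equation}
This covers the Littlewood-Paley function of the subordinated Poisson semigroup.
Both estimates are cases of Theorem \ref{5main}, which deals with Hilbert space
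valued multipliers on the right half-plane under H\"ormander's condition of order
$s>\frac12$. That generality is needed for the square function of dyadic ergodic
averages, whose symbol is unbounded on every larger sector.

The proof has two steps. We first write $x=y+Bu$, where $y$ is bounded, the left
and right supports of $u$ have small trace, and $-B$ generates a semigroup
subordinated to $(T_t)_{t\geq0}$. What lies under the left support contributes to
the row part, what lies under the right support contributes to the column part,
and the remaining corner of $T_t(u)$ is controlled by $L^1$-contractivity alone.
Second, we choose the subordination according to the multiplier.

Decompositions of this type go back to the filling scheme of ergodic theory
\cite{CO,K}. The idea of replacing the Calder\'on-Zygmund decomposition by an
obstacle problem for a fractional power of the generator is due to Ouyang, Spector
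and Stockdale \cite{OSS}, who used it to prove a dimension free weak type estimate
for the Euclidean Riesz transform. For symmetric Markov semigroups on a measure
space, (\ref{1calc}) is close in spirit to their argument. What we add is the
two-sided noncommutative decomposition, valid without positivity or symmetry, and
the adapted subordination, which gives the index $\frac12$. For the latter we use
Rubio de Francia's iteration \cite{RF}.

Section 2 introduces a weak type gauge and shows that it yields column and row
decompositions. Section 3 contains the functional calculus and the choice of the
subordination, and Section 4 the obstacle problem. Section 5 gives the main
theorem, its consequences and its sharpness, and Section 6 gives examples. In
Section 7 we apply a Banach lattice version of the decomposition to solve
\cite[Problem 10]{X1}, which asks for a vector valued weak type maximal ergodic
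inequality and was left open there even for $\ell^q$.

\bigskip
Throughout, $\Sigma_\theta=\{z\neq0:\vert{\rm Arg}(z)\vert<\theta\}$, and
$\norm{\ }_{\infty,\theta}$ is the supremum norm on that sector. A function of
$H^\infty(\Sigma_\theta)$ belongs to $H_0^\infty(\Sigma_\theta)$ if it is
$O(\min\{\vert z\vert^a,\vert z\vert^{-a}\})$ for some $a>0$. We write
$e^\perp=1-e$ for a projection $e$. Constants such as $C_s$ depend only on their
subscripts and may change from line to line.

\section{Column and row square functions in weak $L^1$.}

\noindent{\it 2.A. Background.}

\smallskip
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$.
We refer to \cite{FK} for measurable operators and for the spaces $L^p(\M)$. For a
measurable operator $a$ we set
$$
\norm{a}_{1,\infty}=\sup_{\lambda>0}\,\lambda\,
\tau\bigl(\chi_{(\lambda,\infty)}(\vert a\vert)\bigr).
$$
This quantity is the same for $a$ and $a^*$, and
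$\norm{a+b}_{1,\infty}\leq2\norm{a}_{1,\infty}+2\norm{b}_{1,\infty}$.

If $a\in L^2(\M)$ is positive and $q$ is a projection, then
\begin{equation}\label{2cheb}
\tau\bigl(\chi_{(\lambda,\infty)}(a)\bigr)\leq
\tau(q)+\lambda^{-2}\norm{aq^\perp}_2^2 .
\end{equation}
Indeed let $f=\chi_{(\lambda,\infty)}(a)$ and $f_0=f\wedge q^\perp$. Then $f-f_0$
is equivalent to a subprojection of $q$, and
$\lambda^2\tau(f_0)\leq\norm{af_0}_2^2\leq\norm{aq^\perp}_2^2$.

For any projections $e,f$ and any $a\in L^1(\M)$, we have
\begin{equation}\label{2pinch}
\norm{eaf}_1+\norm{e^\perp af^\perp}_1\leq\norm{a}_1 .
\end{equation}
This holds because the two operators on the left have orthogonal left supports
and orthogonal right supports, and their sum is
$\frac12\bigl(a+(2e-1)a(2f-1)\bigr)$.

Let $H$ be a separable Hilbert space with orthonormal basis $(h_k)$, and let
$L^2(\M;H)$ be the Hilbertian tensor product of $L^2(\M)$ and $H$. It is an
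$\M$-bimodule. Following \cite[Section 2]{JLX}, we associate with
$U=\sum_k u_k\otimes h_k\in L^2(\M;H)$ the positive elements
$$
S_c(U)=\Bigl(\sum_k u_k^*u_k\Bigr)^{\frac12}\qquad\hbox{and}\qquad
S_r(U)=\Bigl(\sum_k u_ku_k^*\Bigr)^{\frac12}
$$
of $L^2(\M)$. They do not depend on the basis, and for
$H=L^2(\Rdb_+,\frac{dt}{t})$ they are the square functions of the introduction.
For any projection $q$,
\begin{equation}\label{2module}
\norm{S_c(U)q}_2=\norm{Uq}_2\qquad\hbox{and}\qquad
\norm{S_r(U)q}_2=\norm{qU}_2 .
\end{equation}

The number $\norm{S_c(U)}_1\in[0,\infty]$ is the norm of the column $(u_k)$ in
$L^1(\M\overline{\otimes}B(\ell^2))$. By duality it is a supremum of moduli of
continuous linear functionals on $L^2(\M;H)$. Hence it is lower semicontinuous,
and for any Bochner integrable function $V$ with values in $L^2(\M;H)$,
\begin{equation}\label{2mink}
\Bignorm{S_c\Bigl(\int V(t)\,dt\Bigr)}_1\leq\int\norm{S_c(V(t))}_1\,dt .
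\end{equation}
Note also that $\norm{S_c(a\otimes h)}_1=\norm{a}_1\norm{h}$.

\bigskip\noindent{\it 2.B. A two-sided gauge.}

\begin{definition}
For $U\in L^2(\M;H)$ and $\lambda>0$, we let
$$
N_\lambda(U)=\inf\bigl\{\lambda\tau(e)+\lambda\tau(f)+
\lambda^{-1}\norm{e^\perp Uf^\perp}_2^2\bigr\},
$$
where the infimum runs over all projections $e,f$ of $\M$. We set
$N(U)=\sup_{\lambda>0}N_\lambda(U)$.
\end{definition}

For $c>0$ we have $N_\lambda(cU)=cN_{\lambda/c}(U)$, so $N$ is positively
homogeneous. Moreover
\begin{equation}\label{2cont}
N_\lambda(U)^{\frac12}\leq N_\lambda(U')^{\frac12}
+\lambda^{-\frac12}\norm{U-U'}_2 .
\end{equation}
Thus any estimate $N(U)\leq\kappa$ is preserved by limits in $L^2(\M;H)$.

The next statement turns projections which depend on $\lambda$ into a single
decomposition. The triangular splitting in its proof is modeled on the one used
for martingales in \cite{R2}.

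\begin{proposition}\label{2split}
Let $\kappa>0$ and let $U\in L^2(\M;H)$ with $N(U)\leq\kappa$. Then $U=U_c+U_r$
for some $U_c,U_r\in L^2(\M;H)$ such that
$$
\norm{S_c(U_c)}_{1,\infty}\leq16\kappa\qquad\hbox{and}\qquad
\norm{S_r(U_r)}_{1,\infty}\leq16\kappa .
$$
In particular if $H=\Cdb$, then $\norm{U}_{1,\infty}\leq64\kappa$.
\end{proposition}

\begin{proof}
We may assume that $\kappa=1$. For $j\in\Zdb$, choose projections $e_j,f_j$ of
trace at most $2^{1-j}$ such that $\norm{e_j^\perp Uf_j^\perp}_2^2\leq2^{j+1}$.
Set
$$
p_j=\bigvee_{i\geq j}e_i,\qquad q_j=\bigvee_{i\geq j}f_i,\qquad
W_j=p_j^\perp Uq_j^\perp .
$$
The projections $p_j$ and $q_j$ decrease with $j$ and have trace at most
$2^{2-j}$, and $\norm{W_j}_2^2\leq2^{j+1}$. Hence $W_j\to U$ when $j\to+\infty$,
and $W_j\to0$ when $j\to-\infty$.

We have $W_{j+1}-W_j=c_j+r_j$, where
$$
c_j=p_{j+1}^\perp U(q_j-q_{j+1})\qquad\hbox{and}\qquad
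r_j=(p_j-p_{j+1})Uq_j^\perp .
$$
The $c_j$ are pairwise orthogonal and $\sum_j\norm{c_j}_2^2\leq\norm{U}_2^2$. The
same holds for the $r_j$. Therefore $U_c=\sum_jc_j$ and $U_r=\sum_jr_j$ are well
defined, and their sum is $U$.

Both $c_j$ and $r_j$ are obtained by multiplying $W_{j+1}$ by projections, so
their squared norms are at most $2^{j+2}$. For any $k\in\Zdb$,
$$
U_cq_k^\perp=\sum_{j<k}c_j\qquad\hbox{and}\qquad p_k^\perp U_r=\sum_{j<k}r_j ,
$$
and these two elements have squared norms at most $2^{k+2}$. By (\ref{2cheb}) and
(\ref{2module}),
$$
\tau\bigl(\chi_{(2^k,\infty)}(S_c(U_c))\bigr)\leq2^{2-k}+2^{-2k}2^{k+2}=2^{3-k},
$$
and likewise for $S_r(U_r)$. This gives the two estimates. The last assertion
follows from the quasi-triangle inequality.
\end{proof}

\section{Functional calculus and adapted subordination.}

\noindent{\it 3.A. H\"ormander classes on the half-plane.}

\begin{definition}
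A $c_0$-semigroup $(T_t)_{t\geq0}$ of contractions on $L^2(\M)$ is called
admissible if $\norm{T_t(x)}_1\leq\norm{x}_1$ for any $t\geq0$ and any
$x\in L^1(\M)\cap L^2(\M)$.
\end{definition}

Every noncommutative diffusion semigroup in the sense of \cite[Section 5]{JLX} is
admissible. We fix an admissible semigroup and denote its generator on $L^2(\M)$
by $-A$.

Let $0<s<1$. For $G\colon\Rdb\to H$ we set
$$
[G]_s^2=\iint_{\Rdb^2}
\frac{\norm{G(\xi)-G(\zeta)}^2}{\vert\xi-\zeta\vert^{1+2s}}\,d\xi\,d\zeta
\qquad\hbox{and}\qquad\norm{G}_{W^{s,2}}=\norm{G}_2+[G]_s .
$$
With $\widehat{k}(\xi)=\int e^{-it\xi}k(t)\,dt$, Plancherel's Theorem gives a
constant $c_s\in(0,\infty)$ such that
\begin{equation}\label{3planch}
[\,\widehat{k}\,]_s^2=c_s\int_{\Rdb}\norm{k(t)}^2\,\vert t\vert^{2s}\,dt,
\qquad k\in L^2(\Rdb;H).
\end{equation}
It follows that
\begin{equation}\label{3interp}
\norm{G}_{W^{s,2}}\leq C_s\norm{G}_2^{1-s}
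\bigl(\norm{G}_2+\norm{G'}_2\bigr)^s .
\end{equation}

Fix $\eta\in C_c^\infty(\Rdb\setminus\{0\})$ equal to $1$ on
$\{\frac12\leq\vert\xi\vert\leq4\}$. We let $\W^s(H)$ be the space of all
continuous functions $\Phi\colon\{{\rm Re}(z)\geq0\}\setminus\{0\}\to H$ which are
analytic on the open half-plane and satisfy
$$
\norm{\Phi}_{(s)}=\sup_z\norm{\Phi(z)}+
\sup_{R>0}\bignorm{\xi\mapsto\eta(\xi)\Phi(iR\xi)}_{W^{s,2}}<\infty .
$$
If $\Phi$ is bounded and analytic on $\Sigma_\theta$ for some
$\theta>\frac{\pi}{2}$, then Cauchy's estimate for $z\Phi'(z)$ and
(\ref{3interp}) yield
\begin{equation}\label{3sector}
\norm{\Phi}_{(s)}\leq C_{s,\theta}\norm{\Phi}_{\infty,\theta}.
\end{equation}

We now define $\Phi(A)$. By Sz.-Nagy's dilation theorem
\cite[Theorem I.8.1]{NF}, there are an isometry $J$ from $L^2(\M)$ into a Hilbert
space and a spectral measure $E$ on $\Rdb$ such that
$$
T_t=J^*\Bigl(\int_{\Rdb}e^{-it\xi}\,dE(\xi)\Bigr)J,\qquad t\geq0 .
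$$
For a bounded Borel function $G=\sum_kG_kh_k\colon\Rdb\to H$ and $x\in L^2(\M)$,
we let
$$
\pi(G)x=\sum_kJ^*\Bigl(\int G_k\,dE\Bigr)Jx\otimes h_k .
$$
With $\mu_x=\langle E(\cdot)Jx,Jx\rangle$, we have
\begin{equation}\label{3L2}
\norm{\pi(G)x}_2^2\leq\int_{\Rdb}\norm{G(\xi)}^2\,d\mu_x(\xi).
\end{equation}
For $\Phi\in\W^s(H)$ we set $\Phi(A)=\pi(G)$, where $G(\xi)=\Phi(i\xi)$ for
$\xi\neq0$ and $G(0)=0$. This is a bounded operator from $L^2(\M)$ into
$L^2(\M;H)$. When $H=\Cdb$, it is the usual functional calculus on the closure of
the range of $A$, extended by $0$ on the kernel of $A$.

\begin{lemma}\label{3approx}
Let $\Phi\in\W^s(H)$. For $n\geq1$, let $\Phi_n=g_n\Phi$, where
$g_n(z)=\frac{n}{n+z}\cdot\frac{nz}{1+nz}$.
\begin{enumerate}
\item[(1)] We have $\norm{\Phi_n}_{(s)}\leq C_s\norm{\Phi}_{(s)}$, and $\Phi_n$ is
the Laplace transform of a function $K_n\in L^2(\Rdb_+;H)$.
\item[(2)] For $\varepsilon>0$, the operator
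$$
\Phi_n(A+\varepsilon)\colon x\longmapsto
\int_0^\infty e^{-\varepsilon t}\,T_t(x)\otimes K_n(t)\,dt
$$
from $L^2(\M)$ into $L^2(\M;H)$ has norm at most $\sup_z\norm{\Phi_n(z)}$.
Moreover
$\lim_{n\to\infty}\lim_{\varepsilon\to0}\Phi_n(A+\varepsilon)x=\Phi(A)x$ for any
$x\in L^2(\M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the closed half-plane we have $\vert g_n(z)\vert\leq1$ and
$\vert zg_n'(z)\vert\leq2$. This gives the estimate in (1). Since
$\vert g_n(z)\vert\leq n/\vert n+z\vert$, the function $\Phi_n$ belongs to the
Hardy space $H^2$, and the Paley-Wiener Theorem provides $K_n$.

By Fubini's Theorem, the operator in (2) equals $\pi(G)$ for
$G(\xi)=\Phi_n(\varepsilon+i\xi)$. The function $\Phi_n$ extends continuously to
$0$, with $\Phi_n(0)=0$, and $g_n\to1$ pointwise away from $0$. Hence (2) follows
from (\ref{3L2}) and dominated convergence.
\end{proof}

\bigskip\noindent{\it 3.B. The choice of a L\'evy density.}

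\smallskip
A nonnegative $\nu\in L^1(\Rdb_+)$ defines the Bernstein function
$\varphi(z)=\int_0^\infty(1-e^{-tz})\nu(t)\,dt$. If $\Psi$ is the Laplace
transform of $K$, then $\varphi\Psi$ is the Laplace transform of
\begin{equation}\label{3L}
L\nu=\Bigl(\int_0^\infty\nu(t)\,dt\Bigr)K-K*\nu .
\end{equation}
We show that $\nu$ can be chosen so as to dominate this kernel.

\begin{proposition}\label{3levy}
Let $\frac12<s<1$. Let $\Psi\in\W^s(H)$ with $\norm{\Psi}_{(s)}\leq1$, and assume
that $\Psi$ is the Laplace transform of some $K\in L^2(\Rdb_+;H)$. Then there is a
function $\nu\in L^1(\Rdb_+)$, with $\nu>0$ a.e., such that
$$
\norm{L\nu(t)}\leq C_s\,\nu(t)\qquad\hbox{for a.e. }t>0 .
$$
\end{proposition}

\begin{proof}
We may assume that $K\neq0$. We set $\delta=\norm{K}_2^{-2}$ and consider the
space $X=L^2(\Rdb_+,(\delta^{2s}+t^{2s})\,dt)$, together with its $H$-valued
version $X(H)$. Since $2s>1$, the Cauchy-Schwarz inequality gives
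\begin{equation}\label{3L1}
\norm{\nu}_1\leq C_s\,\delta^{\frac12-s}\norm{\nu}_X,\qquad\nu\in X .
\end{equation}
Thus (\ref{3L}) defines a linear map $L$ on $X$. We claim that
\begin{equation}\label{3claim}
\norm{L\nu}_{X(H)}\leq C_s\norm{\nu}_X,\qquad\nu\in X .
\end{equation}

Put $G(\xi)=\Psi(i\xi)$, so that $G=\widehat{K}$ a.e. and $\norm{G(\xi)}\leq1$.
Then $\norm{K*\nu}_2\leq\norm{\nu}_2$. By (\ref{3L1}) and the choice of $\delta$,
$$
\delta^s\norm{L\nu}_2\leq\delta^s\norm{\nu}_1\norm{K}_2+\delta^s\norm{\nu}_2
\leq C_s\norm{\nu}_X .
$$
The Fourier transform of $L\nu$ is $\phi G$, where
$\phi=\widehat{\nu}(0)-\widehat{\nu}$. In view of (\ref{3planch}), it remains to
estimate $[\phi G]_s$. We write
$$
\phi(\xi)G(\xi)-\phi(\zeta)G(\zeta)
=\phi(\xi)\bigl(G(\xi)-G(\zeta)\bigr)
+\bigl(\widehat{\nu}(\zeta)-\widehat{\nu}(\xi)\bigr)G(\zeta).
$$
The contribution of the last term is at most
$[\,\widehat{\nu}\,]_s\leq C_s\norm{\nu}_X$.

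For the other one, let $\alpha=s-\frac12$ and
$I_j=\{2^j\leq\vert\xi\vert\leq2^{j+1}\}$ for $j\in\Zdb$. Then
\begin{equation}\label{3local}
\int_{I_j}\int_{\Rdb}
\frac{\norm{G(\xi)-G(\zeta)}^2}{\vert\xi-\zeta\vert^{1+2s}}\,d\zeta\,d\xi
\leq C_s2^{-2\alpha j}.
\end{equation}
Indeed a dilation reduces this to $j=0$. In that case, the part where
$\frac12\leq\vert\zeta\vert\leq4$ is at most $[\eta G]_s^2\leq1$. On the remaining
part we have $\vert\xi-\zeta\vert\geq\frac12$, and we use the bound on $G$.

Next let $\omega(r)=r^{-\alpha}\min\{1,r\}$. For $\xi\in I_j$ we have
$\vert1-e^{-it\xi}\vert\leq2\min\{1,2^jt\}$, hence
$$
2^{-\alpha j}\vert\phi(\xi)\vert\leq
2\int_0^\infty\omega(2^jt)\,t^{1+\alpha}\vert\nu(t)\vert\,\frac{dt}{t}\,.
$$
Since $0<\alpha<1$, both $\int_0^\infty\omega(r)\frac{dr}{r}$ and
$\sup_t\sum_j\omega(2^jt)$ are finite. By Cauchy-Schwarz,
$$
\sum_j2^{-2\alpha j}\sup_{I_j}\vert\phi\vert^2
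\leq C_s\sum_j\int_0^\infty\omega(2^jt)\,t^{1+2\alpha}\vert\nu(t)\vert^2\,dt
\leq C_s\int_0^\infty t^{2s}\vert\nu(t)\vert^2\,dt .
$$
Together with (\ref{3local}), this proves (\ref{3claim}).

Let $C$ be the constant in (\ref{3claim}). We define $\nu_0(t)=e^{-t}$ and
$\nu_{n+1}(t)=\norm{L\nu_n(t)}$ for $n\geq0$. Then
$\norm{\nu_n}_X\leq C^n\norm{\nu_0}_X$, so the series
$\nu=\sum_{n\geq0}(2C)^{-n}\nu_n$ converges in $X$. Its sum is positive, and it is
integrable by (\ref{3L1}). Since $L$ is linear and continuous,
$$
\norm{L\nu(t)}\leq\sum_{n\geq0}(2C)^{-n}\nu_{n+1}(t)\leq2C\nu(t)
$$
for a.e. $t>0$.
\end{proof}

\section{An obstacle problem on noncommutative $L^1$-spaces.}

Fix $\lambda>0$. For $z\in L^2(\M)$ with polar decomposition $z=v\vert z\vert$, we
let
$$
\Theta(z)=v\,(\vert z\vert-\lambda)_+\qquad\hbox{and}\qquad
\Pi(z)=z-\Theta(z)=v\min\{\vert z\vert,\lambda\}.
$$
The right support $\chi_{(\lambda,\infty)}(\vert z\vert)$ of $\Theta(z)$ has finite
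trace, so $\Theta(z)$ belongs to $L^1(\M)$.

\begin{lemma}\label{4lip}
The map $\Theta$ is $1$-Lipschitz on $L^2(\M)$.
\end{lemma}

\begin{proof}
Let $z,z'\in L^2(\M)$. We have
$\tau(\Theta(z)^*\Pi(z))=\lambda\norm{\Theta(z)}_1$, and
$\norm{\Pi(z')}_\infty\leq\lambda$. Hence
${\rm Re}\,\tau\bigl(\Theta(z)^*(\Pi(z)-\Pi(z'))\bigr)\geq0$. Exchanging $z$ and
$z'$ and adding, we see that $\Theta(z)-\Theta(z')$ and $\Pi(z)-\Pi(z')$ have a
nonnegative real inner product. Their sum is $z-z'$, and the result follows.
\end{proof}

The next statement is our substitute for the Calder\'on-Zygmund decomposition.

\begin{theorem}\label{4dec}
Let $(T_t)_{t\geq0}$ be an admissible semigroup such that
$\norm{T_t}_{2\to2}\leq e^{-\varepsilon t}$ for some $\varepsilon>0$. Let
$\nu\in L^1(\Rdb_+)$ be nonnegative and nonzero, and set
$$
B=\int_0^\infty(I-T_t)\,\nu(t)\,dt .
$$
For any $x\in L^1(\M)\cap L^2(\M)$ and any $\lambda>0$, there exist $y$ and $u$ in
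$L^1(\M)\cap L^2(\M)$ with the following properties.
\begin{enumerate}
\item[(1)] We have $x=y+Bu$, with $\norm{y}_\infty\leq\lambda$ and
$\norm{y}_1\leq\norm{x}_1$.
\item[(2)] The left and right supports $e$ and $f$ of $u$ satisfy
$\tau(e)=\tau(f)$ and
$$
\lambda\tau(f)+\int_0^\infty\norm{e^\perp T_t(u)f^\perp}_1\,\nu(t)\,dt
\leq\norm{x}_1 .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\beta=\int_0^\infty\nu(t)\,dt$ and $Q=\int_0^\infty T_t\,\nu(t)\,dt$. Then
$B=\beta I-Q$ and $\norm{Q}_{2\to2}<\beta$. By Lemma \ref{4lip}, the map
$u\mapsto\beta^{-1}\Theta(x+Qu)$ is a strict contraction of $L^2(\M)$. Let $u$ be
its fixed point, which belongs to $L^1(\M)$. We put
$$
z=x+Qu=v\vert z\vert\qquad\hbox{and}\qquad y=\Pi(z).
$$
Then $z=\beta u+y$, that is, $x=y+Bu$. Clearly $\norm{y}_\infty\leq\lambda$.

We have $f=\chi_{(\lambda,\infty)}(\vert z\vert)$. The partial isometry $w=vf$
satisfies $w^*w=f$ and $ww^*=e$, so that $\tau(e)=\tau(f)<\infty$ and
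$w\in L^2(\M)$. Moreover
\begin{equation}\label{4w}
\tau(w^*u)=\norm{u}_1\qquad\hbox{and}\qquad y=\lambda w+e^\perp yf^\perp .
\end{equation}
By (\ref{2pinch}), any $a\in L^1(\M)$ satisfies
\begin{equation}\label{4pinch}
\vert\tau(w^*a)\vert+\norm{e^\perp af^\perp}_1\leq\norm{a}_1 .
\end{equation}
We apply this with $a=T_t(u)$. Since $\norm{T_t(u)}_1\leq\norm{u}_1=\tau(w^*u)$, we
obtain
$$
\norm{e^\perp T_t(u)f^\perp}_1\leq{\rm Re}\,\tau\bigl(w^*(u-T_t(u))\bigr).
$$
The left hand side is lower semicontinuous in $t$, hence measurable. Let $D$ be
the integral in (2). Integrating against $\nu$ and using (\ref{4w}), we find
$$
D\leq{\rm Re}\,\tau(w^*Bu)={\rm Re}\,\tau\bigl(w^*(x-y)\bigr)
={\rm Re}\,\tau(w^*x)-\lambda\tau(f).
$$
Thus $\lambda\tau(f)+D\leq\vert\tau(w^*x)\vert$, which proves (2).

Finally $e^\perp uf^\perp=0$, hence
$e^\perp yf^\perp=e^\perp xf^\perp+e^\perp Q(u)f^\perp$. By (\ref{2mink}), the
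last term has $L^1$-norm at most $D$. Therefore
$$
\norm{y}_1\leq\lambda\tau(f)+D+\norm{e^\perp xf^\perp}_1
\leq\vert\tau(w^*x)\vert+\norm{e^\perp xf^\perp}_1\leq\norm{x}_1,
$$
by (\ref{4w}) and (\ref{4pinch}).
\end{proof}

\section{Weak type estimates.}

Throughout this section, $(T_t)_{t\geq0}$ is an admissible semigroup with
generator $-A$. None of the constants depends on $\M$ or on the semigroup.

\bigskip\noindent{\it 5.A. The main theorem.}

\begin{theorem}\label{5main}
Let $\frac12<s<1$, let $H$ be a separable Hilbert space and let $\Phi\in\W^s(H)$.
For any $x\in L^1(\M)\cap L^2(\M)$, we have
$$
N(\Phi(A)x)\leq C_s\norm{\Phi}_{(s)}\norm{x}_1 .
$$
Consequently there is a decomposition $\Phi(A)x=U_c+U_r$ in $L^2(\M;H)$ such that
$$
\norm{S_c(U_c)}_{1,\infty}+\norm{S_r(U_r)}_{1,\infty}
\leq C_s\norm{\Phi}_{(s)}\norm{x}_1 .
$$
\end{theorem}

\begin{proof}
The second assertion follows from the first one and Proposition \ref{2split}. By
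Lemma \ref{3approx}, (\ref{2cont}) and homogeneity, it is enough to consider a
function $\Psi$ with $\norm{\Psi}_{(s)}\leq1$ which is the Laplace transform of
some $K\in L^2(\Rdb_+;H)$, and to show that for any $\varepsilon,\lambda>0$,
$$
N_\lambda(\Psi(A+\varepsilon)x)\leq C_s\norm{x}_1 .
$$

Let $\nu$ and $C$ be the density and the constant given by Proposition
\ref{3levy}. We apply Theorem \ref{4dec} with this density to the semigroup
$T_t^\varepsilon=e^{-\varepsilon t}T_t$. This gives $x=y+Bu$ and projections
$e,f$. Since $\norm{y}_2^2\leq\norm{y}_\infty\norm{y}_1$, we have
\begin{equation}\label{5good}
\norm{\Psi(A+\varepsilon)y}_2^2\leq\lambda\norm{x}_1 .
\end{equation}

The functions $e^{-\varepsilon t}K(t)$ and $\nu(t)$ are integrable. Hence Fubini's
Theorem and (\ref{3L}) give
$$
\Psi(A+\varepsilon)Bu=\int_0^\infty T_t^\varepsilon(u)\otimes L\nu(t)\,dt .
$$
Let $V=e^\perp\bigl(\Psi(A+\varepsilon)Bu\bigr)f^\perp$. By (\ref{2mink}),
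Proposition \ref{3levy} and Theorem \ref{4dec} (2),
$$
\norm{S_c(V)}_1\leq\int_0^\infty
\norm{e^\perp T_t^\varepsilon(u)f^\perp}_1\,\norm{L\nu(t)}\,dt\leq C\norm{x}_1 .
$$
We now set $q=\chi_{(\lambda,\infty)}(S_c(V))$ and $f_1=f\vee q$. Then
$$
\lambda\tau(e)+\lambda\tau(f_1)\leq(2+C)\norm{x}_1,
$$
and by (\ref{2module}),
\begin{equation}\label{5bad}
\norm{Vf_1^\perp}_2^2\leq\norm{S_c(V)q^\perp}_2^2\leq\lambda\norm{S_c(V)}_1
\leq C\lambda\norm{x}_1 .
\end{equation}
Since $f_1^\perp\leq f^\perp$, we have
$$
e^\perp\bigl(\Psi(A+\varepsilon)x\bigr)f_1^\perp
=e^\perp\bigl(\Psi(A+\varepsilon)y\bigr)f_1^\perp+Vf_1^\perp .
$$
Combining (\ref{5good}) and (\ref{5bad}), we conclude that
$N_\lambda(\Psi(A+\varepsilon)x)\leq(4+3C)\norm{x}_1$.
\end{proof}

\begin{corollary}\label{5calc}
Let $\frac12<s<1$ and $m\in\W^s(\Cdb)$. Then $m(A)$ extends to a bounded operator
from $L^1(\M)$ into $L^{1,\infty}(\M)$, with
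$$
\norm{m(A)x}_{1,\infty}\leq C_s\norm{m}_{(s)}\norm{x}_1 .
$$
In particular (\ref{1calc}) holds for any $\theta>\frac{\pi}{2}$, and
\begin{equation}\label{5bip}
\norm{A^{i\gamma}x}_{1,\infty}\leq
C_s(1+\vert\gamma\vert)^s\,e^{\frac{\pi}{2}\vert\gamma\vert}\,\norm{x}_1,
\qquad\gamma\in\Rdb .
\end{equation}
\end{corollary}

\begin{proof}
For $x\in L^1(\M)\cap L^2(\M)$, the estimate follows from Theorem \ref{5main} and
the last assertion of Proposition \ref{2split}. It extends to $L^1(\M)$ by
density. Then (\ref{1calc}) follows from (\ref{3sector}). For $m(z)=z^{i\gamma}$
and any $0<s<1$, (\ref{3interp}) gives
\begin{equation}\label{5norm}
\norm{m}_{(s)}\leq C_s(1+\vert\gamma\vert)^se^{\frac{\pi}{2}\vert\gamma\vert},
\end{equation}
whence (\ref{5bip}).
\end{proof}

\begin{remark}\label{5Lp}
The classical proof of the Marcinkiewicz Theorem applies here, with spectral
truncations of $\vert x\vert$. It shows that $m(A)$ is bounded on $L^p(\M)$ for
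$1<p<2$, with norm $O((p-1)^{-1})\norm{m}_{(s)}$ when $p\to1$. For diffusion
semigroups, duality gives the range $p>2$. Thus the $L^p$ calculus asked for in
\cite[Remark 5.9]{JLX} is contained in the endpoint estimate, and no dilation of
the semigroup on $L^p$ is needed.
\end{remark}

\bigskip\noindent{\it 5.B. Square functions.}

\begin{corollary}\label{5sq}
Let $\theta>\frac{\pi}{2}$ and $F\in H_0^\infty(\Sigma_\theta)$. For any
$x\in L^1(\M)\cap L^2(\M)$, the function $t\mapsto F(tA)x$ has a decomposition
$U_c+U_r$ satisfying (\ref{1sq}).

In particular, let $0<\alpha<1$ and $P_t=e^{-tA^\alpha}$. Then
$t\frac{\partial}{\partial t}P_t(x)=U_c(t)+U_r(t)$, with
$$
\Bignorm{\Bigl(\int_0^\infty U_c(t)^*U_c(t)\,\frac{dt}{t}\Bigr)^{\frac12}}_{1,\infty}
+\Bignorm{\Bigl(\int_0^\infty U_r(t)U_r(t)^*\,\frac{dt}{t}\Bigr)^{\frac12}}_{1,\infty}
\leq C_\alpha\norm{x}_1 .
$$
\end{corollary}

\begin{proof}
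Let $H=L^2(\Rdb_+,\frac{dt}{t})$, and let $\Phi(z)\in H$ be the function
$t\mapsto F(tz)$. The decay of $F$ shows that $\Phi$ is bounded and analytic on
$\Sigma_\theta$. Pairing with compactly supported elements of $H$ and using
Fubini's Theorem, we see that $\Phi(A)x$ is the function $t\mapsto F(tA)x$. The
result follows from (\ref{3sector}) and Theorem \ref{5main}.

For the second part, take $F(z)=-z^\alpha e^{-z^\alpha}$ and
$\frac{\pi}{2}<\theta<\min\{\pi,\frac{\pi}{2\alpha}\}$, and change $t$ into
$t^{1/\alpha}$.
\end{proof}

We next consider the ergodic averages $M_t=\frac1t\int_0^tT_r\,dr$. For measure
preserving transformations, the weak type $(1,1)$ of their dyadic square function
is proved in \cite{JOR}. See \cite{HX} for a related estimate for operator valued
functions on $\Rdb^d$.

\begin{corollary}\label{5erg}
For any $x\in L^1(\M)\cap L^2(\M)$, there exist sequences $(c_j)_{j\in\Zdb}$ and
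$(r_j)_{j\in\Zdb}$ in $L^2(\M)$ such that $M_{2^{j+1}}(x)-M_{2^j}(x)=c_j+r_j$ and
$$
\Bignorm{\Bigl(\sum_jc_j^*c_j\Bigr)^{\frac12}}_{1,\infty}+
\Bignorm{\Bigl(\sum_jr_jr_j^*\Bigr)^{\frac12}}_{1,\infty}\leq C\norm{x}_1,
$$
where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
Let $a(z)=\int_0^1e^{-rz}\,dr$ and $b(z)=a(2z)-a(z)$. Then
$b(2^jA)=M_{2^{j+1}}-M_{2^j}$. On the closed half-plane we have
$$
\vert b(z)\vert\leq C\min\{\vert z\vert,\vert z\vert^{-1}\}
\qquad\hbox{and}\qquad
\vert b'(z)\vert\leq C\min\{1,\vert z\vert^{-1}\}.
$$
Thus $\Phi(z)=(b(2^jz))_{j\in\Zdb}$ is bounded with values in $\ell^2_{\Zdb}$. It
is continuous away from $0$ and analytic on the open half-plane.

For $R>0$, let $G_R(\xi)=\eta(\xi)b(iR\xi)$. Then
$\norm{G_R}_2\leq C\min\{R,R^{-1}\}$ and $\norm{G_R'}_2\leq C\min\{R,1\}$. By
(\ref{3interp}) with $s=\frac34$,
$$
\norm{G_R}_{W^{s,2}}\leq C\min\{R,R^{-\frac14}\}.
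$$
Hence $\sum_j\norm{G_{2^jR}}_{W^{s,2}}^2$ is bounded independently of $R$. This
shows that $\Phi\in\W^{s}(\ell^2_{\Zdb})$, and Theorem \ref{5main} applies.
\end{proof}

When $\M$ is commutative, $S_c$ and $S_r$ coincide and are subadditive. In that
case the last two corollaries say that the usual square functions are of weak
type $(1,1)$.

\bigskip\noindent{\it 5.C. Sharpness.}

\begin{proposition}\label{5sharp}\
\begin{enumerate}
\item[(1)] Corollary \ref{5calc} fails for every $s<\frac12$.
\item[(2)] The estimate (\ref{1calc}) fails for every $\theta<\frac{\pi}{2}$, even
for a symmetric Markov semigroup on a probability space.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Consider the translation semigroup on $\Rdb$, for which $A$ is the
derivative. Let $\gamma>0$ and $x_h=h^{-1}\chi_{[0,h]}$. For $t>h$,
$$
(A^{i\gamma}x_h)(t)=\frac{t^{-i\gamma}-(t-h)^{-i\gamma}}{h\,\Gamma(1-i\gamma)}\,,
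$$
which tends to $t^{-1-i\gamma}/\Gamma(-i\gamma)$ when $h\to0$. Hence the weak type
norm of $A^{i\gamma}$ is at least
$$
\vert\Gamma(-i\gamma)\vert^{-1}
=\Bigl(\frac{\gamma\sinh(\pi\gamma)}{\pi}\Bigr)^{\frac12}.
$$
This is of order $\gamma^{\frac12}e^{\frac{\pi}{2}\gamma}$ when $\gamma\to\infty$.
Comparing with (\ref{5norm}) gives the result.

(2): Let $A$ be the Ornstein-Uhlenbeck operator on the line. If (\ref{1calc}) held
for some $\theta<\frac{\pi}{2}$, then by interpolation $e^{-zA}$ would be bounded
on $L^p$ for all $1<p<2$ and all $z\in\Sigma_{\frac{\pi}{2}-\theta}$. However the
largest sector on which these operators are bounded on $L^p$ has angle
$\frac{\pi}{2}-\arcsin\vert1-\frac2p\vert$ (see \cite{E,GMMST}). This angle tends
to $0$ when $p\to1$.
\end{proof}

We do not decide the limiting case $s=\frac12$. We also make no claim about the
function $F(z)=ze^{-z}$, that is, about $\alpha=1$ in Corollary \ref{5sq}.

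\section{Examples.}

\noindent{\it 6.A. Group von Neumann algebras.}

\smallskip
Let $G$ be a discrete group with left regular representation $\lambda$, and let
$\psi\colon G\to[0,\infty)$ be conditionally negative definite, with $\psi(1)=0$.
By Schoenberg's Theorem, $T_t(\lambda(g))=e^{-t\psi(g)}\lambda(g)$ defines a
diffusion semigroup on $VN(G)$. Corollary \ref{5calc} gives
$$
\Bignorm{\sum_{\psi(g)\neq0}m(\psi(g))\,a_g\lambda(g)}_{1,\infty}\leq
C_s\norm{m}_{(s)}\,\Bignorm{\sum_ga_g\lambda(g)}_1
$$
for finitely supported families $(a_g)$. No assumption is made on the dimension of
the cocycle associated with $\psi$.

For the word length on a free group, this is the endpoint of the multiplier
theorem of \cite[Section 10]{JLX}. The constant does not depend on the number of
generators. Since the amplifications of $(T_t)_{t\geq0}$ are admissible as well,
the coefficients $a_g$ may be matrices.

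\bigskip\noindent{\it 6.B. Second quantization.}

\smallskip
Let $-1\leq q\leq1$ and let $(a_t)_{t\geq0}$ be a $c_0$-semigroup of contractions
on a real Hilbert space. The second quantizations $\Gamma_q(a_t)$ form an
admissible semigroup, whether or not $a_t$ is selfadjoint (see
\cite[Section 9]{JLX}). All the estimates of Section 5 therefore hold for it, with
constants independent of $q$ and of the dimension. This includes the Gaussian,
free and Fermionic Ornstein-Uhlenbeck semigroups.

\section{The lattice valued maximal ergodic inequality.}

Let $(\Omega,\mu)$ be a $\sigma$-finite measure space and let $E$ be a UMD Banach
lattice of measurable functions. Moduli and suprema of $E$-valued functions are
taken in the lattice sense. Xu proved that the ergodic averages of any
$c_0$-semigroup of positive contractions on $L^2(\Omega)$ satisfy
\begin{equation}\label{7xu}
\bignorm{\sup_{t>0}\vert M_t(y)\vert}_{L^2(\Omega;E)}\leq
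C_E\norm{y}_{L^2(\Omega;E)}
\end{equation}
(see \cite[Theorem 1]{X1}). The proof is by transference, and $C_E$ depends only
on $E$. The next theorem answers \cite[Problem 10]{X1}.

\begin{theorem}\label{7main}
Let $(T_t)_{t\geq0}$ be a semigroup of contractions on $L^p(\Omega)$ for all
$1\leq p\leq\infty$, which is strongly continuous on $L^2(\Omega)$. Then for any
$x\in L^1(\Omega;E)$ and any $\lambda>0$,
$$
\mu\Bigl\{\bignorm{\sup_{t>0}\vert M_t(x)\vert}_E>\lambda\Bigr\}\leq
\frac{1+9C_E^2}{\lambda}\,\norm{x}_{L^1(\Omega;E)} .
$$
\end{theorem}

We first treat a single positive operator, by means of a discrete form of Theorem
\ref{4dec}.

\begin{lemma}\label{7disc}
Let $S$ be a positive contraction on both $L^1(\Omega)$ and $L^\infty(\Omega)$,
and let $S_n=\frac1n\sum_{k=0}^{n-1}S^k$. For any $x\geq0$ in $L^1(\Omega;E)$, any
integer $n_0\geq1$ and any $\lambda>0$,
$$
\mu\Bigl\{\bignorm{\max_{n\leq n_0}S_n(x)}_E>\lambda\Bigr\}\leq
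\frac{1+9C_E^2}{\lambda}\,\norm{x}_{L^1(\Omega;E)} .
$$
\end{lemma}

\begin{proof}
Let $Z$ be a Poisson random variable with mean $2n$. Then
$$
\frac{1}{2n}\int_0^{2n}e^{-t(I-S)}\,dt
=\frac{1}{2n}\sum_{k\geq0}\mathbb{P}(Z>k)\,S^k .
$$
By Cantelli's inequality, $\mathbb{P}(Z\geq n)\geq\frac23$. So the above operator
dominates $\frac13S_n$, and (\ref{7xu}) gives
\begin{equation}\label{7L2}
\bignorm{\max_{n\leq n_0}S_n(y)}_{L^2(\Omega;E)}\leq3C_E\norm{y}_{L^2(\Omega;E)},
\qquad y\geq0 .
\end{equation}

For $z\in E$, let $\Theta(z)=(1-\lambda/\norm{z})_+\,z$, with $\Theta(0)=0$. This
map is $1$-Lipschitz. Indeed let $a=\norm{z}\geq b=\norm{z'}$. If $b\geq\lambda$,
then
$$
\Theta(z)-\Theta(z')=\Bigl(1-\frac{\lambda}{a}\Bigr)(z-z')
+\Bigl(\frac{\lambda}{b}-\frac{\lambda}{a}\Bigr)z',
$$
and the last term has norm
$\frac{\lambda}{a}(a-b)\leq\frac{\lambda}{a}\norm{z-z'}$. If $b<\lambda$, the
difference has norm $(a-\lambda)_+\leq a-b$.

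Fix $0<\rho<1$. Applying $\Theta$ pointwise, we obtain a strict contraction
$u\mapsto\Theta(x+\rho Su)$ of the positive cone of $L^1(\Omega;E)$. Let $u$ be
its fixed point, let $z=x+\rho Su$ and let $y=z-u$. Then $y\geq0$ and
$x=y+(I-\rho S)u$. Pointwise on $\Omega$, we have
$\norm{z}_E=\norm{u}_E+\norm{y}_E$ and $\norm{y}_E\leq\lambda$, and
$\norm{y}_E=\lambda$ wherever $u\neq0$. Writing $\norm{\ }_p$ for the norm of
$L^p(\Omega;E)$ and integrating, we get
$\norm{u}_1+\norm{y}_1\leq\norm{x}_1+\rho\norm{u}_1$. Hence
\begin{equation}\label{7dec}
\lambda\,\mu\{u\neq0\}\leq\norm{y}_1\leq\norm{x}_1
\qquad\hbox{and}\qquad\norm{y}_2^2\leq\lambda\norm{x}_1 .
\end{equation}

For any $n\leq n_0$,
$$
\rho^{n_0}\sum_{k<n}S^kx\,\leq\,\sum_{k<n}(\rho S)^kx
\,=\,\sum_{k<n}(\rho S)^ky+u-(\rho S)^nu\,\leq\,\sum_{k<n}S^ky+u .
$$
Thus $\rho^{n_0}\max_{n\leq n_0}S_n(x)\leq\max_{n\leq n_0}S_n(y)$ on the set
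$\{u=0\}$. By (\ref{7L2}), (\ref{7dec}) and Chebyshev's inequality,
$$
\mu\Bigl\{\rho^{n_0}\bignorm{\max_{n\leq n_0}S_n(x)}_E>\lambda\Bigr\}\leq
\frac{\norm{x}_1}{\lambda}+\frac{9C_E^2\norm{x}_1}{\lambda}\,.
$$
It remains to let $\rho\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{7main}]
Since $E$ is reflexive, any norm bounded increasing sequence of $E$ converges.
Moreover $M_t(x)$ depends continuously on $t>0$. It therefore suffices to estimate
$\max_{t\in I}\vert M_t(x)\vert$ for a finite set $I$ of positive rational
numbers. Each $M_t$ is a contraction on $L^1(\Omega;E)$, so we may also assume
that $x\in(L^1(\Omega)\cap L^2(\Omega))\otimes E$.

Let $h>0$ be such that $I\subset h\Zdb$, and let $S$ be the linear modulus of
$T_h$. This is a positive contraction on $L^1(\Omega)$ and $L^\infty(\Omega)$
which satisfies $\vert T_h^kx\vert\leq S^k\vert x\vert$ for all $k$ (see
\cite[Section 4.1]{K}). For $t=nh\in I$, the Riemann sum
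$\frac1n\sum_{k<n}T_{kh}(x)$ thus has modulus at most $S_n(\vert x\vert)$. By
Lemma \ref{7disc}, the maximum over $I$ of the moduli of these sums satisfies the
required estimate. When $h\to0$, they converge to $M_t(x)$ in $L^2(\Omega;E)$, and
the estimate passes to the limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CD} A. Carbonaro and O. Dragi\v{c}evi\'c, {\it Functional calculus for
generators of symmetric contraction semigroups}, Duke Math. J. 166 (2017),
937--974.

\bibitem{CO} R. V. Chacon and D. S. Ornstein, {\it A general ergodic theorem},
Illinois J. Math. 4 (1960), 153--160.

\bibitem{C} M. Cowling, {\it Harmonic analysis on semigroups}, Ann. of Math. 117
(1983), 267--283.

\bibitem{DM} X. T. Duong and A. McIntosh, {\it Singular integral operators with
non-smooth kernels on irregular domains}, Rev. Mat. Iberoamericana 15 (1999),
233--265.

\bibitem{E} J. B. Epperson, {\it The hypercontractive approach to exactly bounding
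an operator with complex Gaussian kernel}, J. Funct. Anal. 87 (1989), 1--30.

\bibitem{FK} T. Fack and H. Kosaki, {\it Generalized $s$-numbers of
$\tau$-measurable operators}, Pacific J. Math. 123 (1986), 269--300.

\bibitem{FMS} T. Ferguson, T. Mei and B. Simanek, {\it $H^\infty$-calculus for
semigroup generators on BMO}, Adv. Math. 347 (2019), 408--441.

\bibitem{GMMST} J. Garc\'{\i}a-Cuerva, G. Mauceri, S. Meda, P. Sj\"ogren and
J. L. Torrea, {\it Functional calculus for the Ornstein-Uhlenbeck operator},
J. Funct. Anal. 183 (2001), 413--450.

\bibitem{GMST} J. Garc\'{\i}a-Cuerva, G. Mauceri, P. Sj\"ogren and J. L. Torrea,
{\it Spectral multipliers for the Ornstein-Uhlenbeck semigroup}, J. Anal. Math. 78
(1999), 281--305.

\bibitem{HX} G. Hong and B. Xu, {\it A noncommutative weak type $(1,1)$ estimate
for a square function from ergodic theory}, J. Funct. Anal. 280 (2021), 108959.

\bibitem{JOR} R. L. Jones, I. V. Ostrovskii and J. M. Rosenblatt, {\it Square
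functions in ergodic theory}, Ergodic Theory Dynam. Systems 16 (1996), 267--305.

\bibitem{JLX} M. Junge, C. Le Merdy and Q. Xu, {\it $H^\infty$ functional calculus
and square functions on noncommutative $L^p$-spaces}, Ast\'erisque 305 (2006).

\bibitem{JM} M. Junge and T. Mei, {\it BMO spaces associated with semigroups of
operators}, Math. Ann. 352 (2012), 691--743.

\bibitem{K} U. Krengel, {\it Ergodic theorems}, de Gruyter, Berlin, 1985.

\bibitem{LLL} X. Lai, B. Li and J. Li, {\it Optimal orders for Hilbert-valued
Littlewood-Paley functions of symmetric semigroups}, arXiv:2611.10710.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, {\it A dimension-free
weak-type $(1,1)$ bound for the vector Riesz transform}, preprint, 2026.

\bibitem{P1} J. Parcet, {\it Pseudo-localization of singular integrals and
noncommutative Calder\'on-Zygmund theory}, J. Funct. Anal. 256 (2009), 509--593.

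\bibitem{P2} J. Parcet, {\it The impact of Schur multipliers in harmonic analysis
and operator algebras}, arXiv:2510.17732.

\bibitem{R1} N. Randrianantoanina, {\it Non-commutative martingale transforms},
J. Funct. Anal. 194 (2002), 181--212.

\bibitem{R2} N. Randrianantoanina, {\it A weak type inequality for non-commutative
martingales and applications}, Proc. London Math. Soc. 91 (2005), 509--542.

\bibitem{RF} J. L. Rubio de Francia, {\it Factorization theory and $A_p$ weights},
Amer. J. Math. 106 (1984), 533--547.

\bibitem{S} E. M. Stein, {\it Topics in harmonic analysis related to the
Littlewood-Paley theory}, Ann. of Math. Studies 63, Princeton, 1970.

\bibitem{NF} B. Sz.-Nagy and C. Foias, {\it Harmonic analysis of operators on
Hilbert space}, North-Holland, Amsterdam, 1970.

\bibitem{X1} Q. Xu, {\it $H^\infty$ functional calculus and maximal inequalities
for semigroups of contractions on vector-valued $L_p$-spaces}, Int. Math. Res.
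Not. (2015), 5715--5732; arXiv:1402.2344.

\bibitem{X2} Q. Xu, {\it Holomorphic functional calculus and vector-valued
Littlewood-Paley-Stein theory for semigroups}, arXiv:2105.12175.

\bibitem{Y} F. J. Yeadon, {\it Ergodic theorems for semifinite von Neumann
algebras I}, J. London Math. Soc. 16 (1977), 326--332.

\end{thebibliography}

\end{document}
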